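\documentclass[a4paper,11pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\dU}{\mathrm{d}\Upsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\pc}{p_{\mathrm{c}}}
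\renewcommand{\rho}{\varrho}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Persistent currents in the Bose gas at positive temperature in the Gross--Pitaevskii limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the time evolution of $N$ interacting bosons on a three-dimensional torus in the Gross--Pitaevskii limit, at a fixed fraction of the critical temperature. The gas moves in an external potential and may be weakly coupled to an arbitrary heat reservoir, so its momentum is not conserved. We prove that a local minimizer of the Gross--Pitaevskii functional that is protected by a mountain pass of height $\cD$ gives rise to metastable many-body states with lifetime at least $\exp((\cD-o(1))\beta N)$, where $\beta N\sim N^{1/3}$. This is the exponent predicted by the theory of thermal activation. In particular, a quantized flow of the condensate through the thermal cloud and past a weak obstacle persists for times $\exp(cN^{1/3})$ whenever Landau's criterion holds for the temperature-dependent Bogoliubov dispersion relation.
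\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and main results}

\subsection{Background and summary}

The word superfluidity refers to two different phenomena \cite{Leg}. One is a property of thermal equilibrium: part of the fluid does not follow a slow motion of its container. The other is dynamical: once set in motion around a ring, the fluid keeps flowing, although the walls are at rest and the equilibrium state carries no current. Landau \cite{Lan} related the second phenomenon to a stability criterion for the excitation spectrum. Langer and Fisher \cite{LF} predicted that at positive temperature the current decays by thermal activation, with a lifetime that is exponentially large in the ratio of a free energy barrier to the temperature. Persistent currents have been observed in ring-shaped alkali condensates \cite{Ryu}.

Such experiments are modelled by the Gross--Pitaevskii (GP) limit, in which the scattering length is of order $1/N$ relative to the size of the system. At zero temperature, Bose--Einstein condensation \cite{LS}, superfluidity in the equilibrium sense \cite{LSY} and Bogoliubov's excitation spectrum \cite{BBCS} have been established in this limit. The time-dependent GP equation was derived in \cite{ESY}, see also \cite{Pic,BS}. These derivations concern times that are fixed or grow very slowly with $N$.

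At temperatures comparable to the critical one, the condensate coexists with a macroscopic thermal cloud. The free energy up to $o(N)$ and the one-particle density matrix in the GP limit were computed in \cite{DSY} for a trapped gas and in \cite{DS} for a homogeneous gas. Our starting point is the article of Boccato, Deuchert and Stocker \cite{BDS}, extended in \cite{CD}. It gives an upper bound for the free energy to order $N^{2/3}$, in which the temperature-dependent Bogoliubov dispersion relation of Lee and Yang \cite{LY} appears. For mean-field interactions, the Gibbs state has been described in \cite{DNN,DNR}, and the dynamics on times of order one in \cite{CDS}.

We are not aware of a derivation of persistent currents from the many-body dynamics of a dilute gas at positive temperature. Operator-algebraic formulations of the question can be found in \cite{SW}. The difficulty is that no conservation law protects the current. The barrier is of order $N$, whereas the thermal cloud has an energy of order $N^{5/3}$ at its disposal. Conservation of the free energy does not help either, since it allows the state to leak slowly into the region of lower free energy behind the barrier.

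In this article we prove that the leak is exponentially small. We show that local minimizers of the GP functional remain stable under the full many-body evolution up to the Langer--Fisher time, also in the presence of a heat reservoir. For a uniform flow, the condition for stability is Landau's criterion for the dispersion relation in \cite{LY,BDS}. The proof does not approximate the dynamics. It bounds the flux through the barrier by the Gibbs weight of the barrier, and it estimates this weight with the sharp exponent.

\subsection{Notation}

We write $a\lesssim b$ if $a\leq Cb$, and $a\lessapprox b$ if $a\leq C(\ln N)^Cb$. Constants may depend on the potentials, on the ratio $\kappa$ introduced below and on parameters declared to be fixed. They never depend on $N$ or on the reservoir. We set $\Lambda=\mathbb R^3/\mathbb Z^3$, $\Lambda^*=2\pi\mathbb Z^3$, $e_p(x)=e^{\ii p\cdot x}$ and $\hat u(p)=\langle e_p,u\rangle$. The projection onto the modes with $|p|\leq M$ is $P_M$, and its range $\fh_M$ has dimension $d_M$. Norms without subscript and distances are taken in $L^2$, or are operator norms. The second quantization of a one-particle operator $h$ is $\dU(h)$, and $a_p=a(e_p)$.

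\subsection{Hilbert space, Hamiltonian and reservoir}

On $\mathcal H_N=L^2_{\mathrm{sym}}(\Lambda^N)$ we consider
\begin{equation}
H_N=\cK+\cV+\dU(V),\qquad \cK=\sum_{i=1}^N-\Delta_i,\qquad \cV=\sum_{i<j}v_N(x_i-x_j),
\end{equation}
where $v_N(x)=N^2v(N|x|)$. Throughout, $v\geq0$ is compactly supported and $0\neq v(|\cdot|)\in L^2(\mathbb R^3)$. Its scattering length is $\fa>0$, see Appendix~\ref{app:scat}. The external potential $V\in L^\infty(\Lambda)$ describes obstacles. After adding a constant we may assume $V\geq0$. The total momentum is $\mathcal P=\dU(-\ii\nabla)$.

A \emph{reservoir} at inverse temperature $\beta$ consists of a Hilbert space $\fh_{\mathrm R}$ of finite but arbitrarily large dimension, a self-adjoint operator $H_{\mathrm R}$ on it, and a bounded self-adjoint operator $W$ on $L^2(\Lambda)\otimes\fh_{\mathrm R}$. All three may depend on $N$. We normalize $H_{\mathrm R}$ by $\tr e^{-\beta H_{\mathrm R}}=1$. With $W_i$ denoting $W$ acting on particle $i$ and the reservoir, a state $\Gamma$ of the gas evolves as
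\begin{equation}\label{eq:evol}
\Gamma(t)=\tr_{\mathrm R}\big[e^{-\ii t\bH}(\Gamma\otimes e^{-\beta H_{\mathrm R}})e^{\ii t\bH}\big],\qquad \bH=H_N+H_{\mathrm R}+\sum_{i=1}^NW_i .
\end{equation}
The isolated gas corresponds to $W=0$.

\subsection{Free energy and the ideal Bose gas on the torus}

A state is a nonnegative operator $\Gamma$ on $\mathcal H_N$ with unit trace and finite energy. Its one-particle density matrix (1-pdm) $\gamma_\Gamma$ has trace $N$, and its free energy is
\begin{equation}
\mathcal F(\Gamma)=\tr[H_N\Gamma]-\beta^{-1}S(\Gamma),\qquad S(\Gamma)=-\tr[\Gamma\ln\Gamma].
\end{equation}
We fix $\kappa>1$ and put
\begin{equation}
\beta=\kappa\beta_{\mathrm c},\qquad \beta_{\mathrm c}=\frac1{4\pi}\Big(\frac{\zeta(3/2)}{N}\Big)^{2/3},\qquad \rho_0=1-\kappa^{-3/2}.
\end{equation}
Thus $\beta N$ is a constant multiple of $N^{1/3}$, and $\rho_0$ is the condensate fraction of the ideal gas. The thermal cloud of the ideal gas has the 1-pdm and the free energy
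\begin{equation}
\gamma^{\mathrm{th}}=\sum_{p\neq0}\frac{|e_p\rangle\langle e_p|}{e^{\beta p^2}-1},\qquad F_0^+=\frac1\beta\sum_{p\neq0}\ln(1-e^{-\beta p^2}).
\end{equation}
We have $\tr\gamma^{\mathrm{th}}=(1-\rho_0+o(1))N$ and $\|\gamma^{\mathrm{th}}\|\lesssim N^{2/3}$. We measure free energies per particle, after subtracting all terms that do not depend on the shape of the condensate:
\begin{equation}
\ff(\Gamma)=\frac{\mathcal F(\Gamma)-F_*}{N},\qquad F_*=F_0^++N\Big[8\pi\fa(1-\rho_0^2)+(1-\rho_0)\int_\Lambda V\Big].
\end{equation}

\subsection{The Gross--Pitaevskii functional}

On $\cS=\{u\in H^1(\Lambda):\|u\|^2=\rho_0\}$ we define the energy and the momentum
\begin{equation}
\cE(u)=\int_\Lambda|\nabla u|^2+V|u|^2+4\pi\fa|u|^4,\qquad j(u)=\langle u,-\ii\nabla u\rangle .
\end{equation}
The sublevel sets $\cS_E=\{u\in\cS:\cE(u)\leq E\}$ are compact in $L^2$. Let $u_*\in\cS$ and let $\cO=\{e^{\ii\alpha}u_*:\alpha\in\mathbb R\}$ be its orbit. The \emph{depth} of $u_*$ is
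\begin{equation}\label{eq:depth}
\cD(u_*)=\inf_{u(\cdot)}\ \max_{0\leq s\leq1}\cE(u(s))-\cE(u_*)\in[0,\infty].
\end{equation}
The infimum runs over all $H^1$-continuous paths in $\cS$ with $u(0)=u_*$, $u(1)\notin\cO$ and $\cE(u(1))\leq\cE(u_*)$. We say that a state $\Gamma$ is \emph{$\sigma$-close to $u_*$} if
\begin{equation}\label{eq:close}
\ff(\Gamma)\leq\cE(u_*)+\sigma\qquad\text{and}\qquad\langle u_*,\gamma_\Gamma u_*\rangle\geq N(\rho_0^2-\sigma).
\end{equation}

\subsection{Main results}

Our main result states that positive depth implies stability over exponentially long times.

\begin{theorem}\label{thm:main}
Let $u_*\in\cS$ satisfy $\cD(u_*)>0$.
\begin{enumerate}[(a)]
\item Let $s$ be a sufficiently large constant and let $\sigma>0$. For all large $N$, the Gibbs state of $H_N-s\,a^*(u_*)a(u_*)$ at inverse temperature $\beta$ is $\sigma$-close to $u_*$.
\item For every $0<D<\cD(u_*)$ and every $\epsilon>0$ there are $\sigma>0$ and $N_1$ with the following property. If $N\geq N_1$, if $\Gamma$ is $\sigma$-close to $u_*$, and if the reservoir satisfies $\|W\|\leq\sigma$, then
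\begin{equation}\label{eq:main}
\big\|\gamma_{\Gamma(t)}-\gamma^{\mathrm{th}}-N|u_*\rangle\langle u_*|\big\|_1\leq\epsilon N\qquad\text{and}\qquad\big|\tr[\mathcal P\,\Gamma(t)]-Nj(u_*)\big|\leq\epsilon N
\end{equation}
hold for all $|t|\leq\exp(D\beta N)$.
\end{enumerate}
\end{theorem}

The basic example is the flow $u_k=\sqrt{\rho_0}\,e_k$ with $k\in\Lambda^*\setminus\{0\}$. In our units its velocity is $2k$. Landau's criterion for this flow reads
\begin{equation}\label{eq:landau}
2|k\cdot p|<\sqrt{p^4+16\pi\fa\rho_0\,p^2}\qquad\text{for all }p\in\Lambda^*\setminus\{0\}.
\end{equation}

\begin{proposition}\label{prop:landau}
If \eqref{eq:landau} holds, there are $c,C,V_0>0$ such that for $\|V\|_\infty\leq V_0$ there is $u_*\in\cS$ with $\cD(u_*)\geq c$ and $\|u_*-u_k\|_{H^1}\leq C\|V\|_\infty$. If $V=0$ and the opposite strict inequality holds for some $p$, then $u_k$ is not a local minimizer of $\cE$.
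\end{proposition}

\begin{corollary}[Persistent currents]\label{cor:main}
Assume \eqref{eq:landau} and $\|V\|_\infty\leq V_0$, and let $\Gamma$ be the state in Theorem~\ref{thm:main}(a) for the function $u_*$ in Proposition~\ref{prop:landau}. There are $c,C>0$ such that, for every $\epsilon>0$, all sufficiently small $\sigma>0$ and all large $N$,
\begin{equation}
\sup_{|t|\leq\exp(cN^{1/3})}\big|N^{-1}\tr[\mathcal P\,\Gamma(t)]-\rho_0k\big|\leq C\|V\|_\infty+\epsilon
\end{equation}
holds for every reservoir with $\|W\|\leq\sigma$.
\end{corollary}

\begin{remark}
\begin{enumerate}[(a)]
\item The Gibbs state of $H_N$ has zero momentum, because $H_N$ commutes with complex conjugation. The states in Corollary~\ref{cor:main} are therefore macroscopically different from equilibrium. Both $V$ and $W$ can absorb momentum, and their size does not need to decrease with $N$.
\item The persistent momentum is $N\rho_0k$ rather than $Nk$. Only the condensate flows, and the thermal cloud stays at rest. This is Landau's two-fluid picture with superfluid fraction $\rho_0$. The kinetic energy of the normal component appears as the last term in \eqref{eq:liminf} below.
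\item For $k=(2\pi n,0,0)$, condition \eqref{eq:landau} is equivalent to $\fa\rho_0>\pi(n^2-1/4)$. It depends on the temperature through $\rho_0$, and it fails for the ideal gas. The right side of \eqref{eq:landau} is the dispersion relation that enters the free energy bound in \cite{BDS}.
\item The exponent $\beta N\cD(u_*)$ is the free energy of the mountain pass divided by the temperature, as predicted in \cite{LF}. We prove a lower bound for the lifetime only. A matching upper bound requires assumptions on the reservoir, and we do not prove one.
\item Suppose that $V=0$ and that \eqref{eq:landau} is reversed for some $p$. By Propositions~\ref{prop:upper} and \ref{prop:lower}, an arbitrarily small deformation of the condensate $u_k$ then lowers the free energy by an amount of order $N$. The criterion is thus sharp for thermodynamic stability. We make no claim about the dynamics in this case.
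\item Our assumption on $v$ includes the class $L^3$ treated in \cite{BDS}. Hard cores are not covered, since Lemmas~\ref{lem:tilt} and \ref{lem:flux} use the integrability of $v$. The thermodynamic limit is not covered either.
\end{enumerate}
\end{remark}

\subsection{Organization of the article}

In Sections~\ref{sec:trial} and \ref{sec:lower} we show that $\ff$ converges to $\cE$ in the variational sense. For $V=0$ the convergence of the minima is the free energy asymptotics of \cite{DS}. We need the statement for all condensate wave functions and give an independent proof. In Section~\ref{sec:barrier} we deduce an exponential bound for the Gibbs weight of the barrier. Section~\ref{sec:flux} relates the flux through the barrier to this weight. This principle goes back to transition state theory and to the work of Penrose and Lebowitz \cite{PL}. Related bottleneck arguments for quantum spin systems appear in \cite{RPBK,YSL}. Section~\ref{sec:proof} contains the proof of Theorem~\ref{thm:main}. Appendix~\ref{app:scat} recalls facts on the scattering length, and Appendix~\ref{app:GP} treats the GP functional.

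\section{The trial state}\label{sec:trial}

\begin{proposition}\label{prop:upper}
For every $u\in\cS$ there are states $\Gamma_N$ with $\limsup\ff(\Gamma_N)\leq\cE(u)$ and $N^{-1}\langle u,\gamma_{\Gamma_N}u\rangle\to\rho_0^2$.
\end{proposition}

The construction follows \cite[Section~2]{DS}. By density in $H^1$ and a diagonal argument, we may assume $u\in\fh_M$ for some fixed $M$. Put $\varphi=u/\|u\|$.

\subsection{Definition of the trial state}

Let $\mathbf n=(n_p)_{|p|>M}$ be independent random integers $n_p\geq 0$ with weights proportional to $e^{-\beta p^2n_p}$. Their sum has mean $(1-\rho_0+o(1))N$ and variance $O(N^{4/3})$. Let $\pi$ be the law of $\mathbf n$ conditioned on $m:=N-\sum n_p\geq0$. The probability of this event tends to one, and $m/N\to\rho_0$ in probability. With $E_{\mathbf n}=\sum p^2n_p$ we therefore have
\begin{equation}\label{eq:pi}
\sum_{\mathbf n}\pi(\mathbf n)\big(E_{\mathbf n}+\beta^{-1}\ln\pi(\mathbf n)\big)=F_0^++o(N).
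\end{equation}
Let $\psi_{\mathbf n}\in\mathcal H_N$ be the normalized vector with $n_p$ particles in $e_p$ and $m$ particles in $\varphi$. These vectors are orthonormal. Let $f$ be the scattering solution from Appendix~\ref{app:scat} with cutoff $b=N^{-2/3}$, and define
\begin{equation}
\mathcal J=\prod_{i<j}f(x_i-x_j),\qquad\phi_{\mathbf n}=\frac{\mathcal J\psi_{\mathbf n}}{\|\mathcal J\psi_{\mathbf n}\|},\qquad\Gamma_N=\sum_{\mathbf n}\pi(\mathbf n)|\phi_{\mathbf n}\rangle\langle\phi_{\mathbf n}|.
\end{equation}

\subsection{Proof of Proposition~\ref{prop:upper}}

The density of $\psi_{\mathbf n}$ is $\rho=m|\varphi|^2+N-m\lesssim N$. As for every vector with definite occupation numbers, its two- and three-particle densities satisfy
\begin{equation}\label{eq:dens}
\rho^{(2)}(x,y)\leq2\rho(x)\rho(y)-m^2|\varphi(x)\varphi(y)|^2,\qquad\rho^{(3)}(x,y,z)\leq6\rho(x)\rho(y)\rho(z).
\end{equation}
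From $1-\mathcal J^2\leq\sum_{i<j}(1-f(x_i-x_j)^2)$ and \eqref{eq:fbounds} we get $1-\|\mathcal J\psi_{\mathbf n}\|^2\lesssim Nb^2=N^{-1/3}$, uniformly in $\mathbf n$. Hence $\|\phi_{\mathbf n}-\psi_{\mathbf n}\|\to0$. This proves the claim on the 1-pdm, and it shows that $N^{-1}\tr[V\gamma_{\Gamma_N}]\to\int V(|u|^2+1-\rho_0)$.

An integration by parts gives
\begin{equation}\label{eq:ibp}
\langle\mathcal J\psi_{\mathbf n},(\cK+\cV)\mathcal J\psi_{\mathbf n}\rangle=\re\langle\mathcal J^2\psi_{\mathbf n},\cK\psi_{\mathbf n}\rangle+\int\big(|\nabla\mathcal J|^2+\cV\mathcal J^2\big)|\psi_{\mathbf n}|^2 .
\end{equation}
We have $\cK\psi_{\mathbf n}=E_{\mathbf n}\psi_{\mathbf n}+\dU(-\Delta P_M)\psi_{\mathbf n}$, and the last operator has norm at most $M^2N$. The first term on the right side of \eqref{eq:ibp} therefore equals
\[
E_{\mathbf n}\|\mathcal J\psi_{\mathbf n}\|^2+m\|\nabla\varphi\|^2+O(N^{5/6}).
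\]
Since $0\leq f\leq1$, the second term is at most
\[
\frac12\iint(2|\nabla f|^2+v_Nf^2)(x-y)\rho^{(2)}(x,y)\de x\de y+CN^3\|\nabla f\|_1^2\leq\frac{4\pi\fa}N\int(2\rho^2-m^2|\varphi|^4)+o(N).
\]
Here we used \eqref{eq:dens}, \eqref{eq:scat}, \eqref{eq:fbounds} and the smoothness of $\varphi$. Averaged over $\mathbf n$, the right side equals $4\pi\fa N(\|u\|_4^4+2(1-\rho_0^2))+o(N)$.

For the entropy we use \cite[Lemma~2]{Sei06}: for arbitrary rank-one projections $\Pi_\alpha$ and probabilities $\pi_\alpha$,
\[
S\Big(\sum_\alpha\pi_\alpha\Pi_\alpha\Big)\geq-\sum_\alpha\pi_\alpha\ln\pi_\alpha-\ln\Big\|\sum_\alpha\Pi_\alpha\Big\|.
\]
In our case $\sum_{\mathbf n}|\phi_{\mathbf n}\rangle\langle\phi_{\mathbf n}|\leq2\mathcal J^2\leq2$. Together with \eqref{eq:pi} this completes the proof. \qed

\section{Lower bound for the free energy}\label{sec:lower}

We regard $\mathcal H_N$ as a subspace of the Fock space $\mathscr F(\fh_M)\otimes\mathscr F(\fh_M^\perp)$. For $z\in\fh_M$ let $|z\rangle\in\mathscr F(\fh_M)$ be the normalized coherent state, so that $a_p|z\rangle=\hat z(p)|z\rangle$. For a function $h$ on $\fh_M$ and a nonnegative trace class operator $\Gamma$ we define
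\begin{equation}
\Op(h)=\pi^{-d_M}\int_{\fh_M}h(z/\sqrt N)\,|z\rangle\langle z|\de z\otimes1,\qquad\int h\de\nu^M_\Gamma=\tr[\Op(h)\Gamma].
\end{equation}
The measure $\nu^M_\Gamma$ is the Husimi measure of the low modes. We use the following standard facts. The map $\Op$ preserves positivity, satisfies $\Op(1)=1$, and orders polynomials anti-normally. If $h$ is phase invariant, then $\Op(h)$ conserves the particle number. Finally:
\begin{itemize}
\item[(G)] Let $y$ have the law $\nu^M_\Gamma$ and let $y'$ be its projection onto a subspace of dimension $d'$. Then $N\|y'\|^2$ is a mixture of Gamma variables with shape $n+d'$, where $n$ is distributed like the number of particles in that subspace.
\end{itemize}

\begin{proposition}\label{prop:lower}
Let $\Gamma_N$ be states with $\ff(\Gamma_N)\leq C$. There are a phase invariant probability measure $\mu$ on $\cS$ and a vector $J\in\mathbb R^3$ such that the following holds along a subsequence.
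\begin{enumerate}[(a)]
\item For every $M$, $\nu^M_{\Gamma_N}$ converges weakly to the law of $P_Mu$ under $\mu$.
\item $N^{-1}(\gamma_{\Gamma_N}-\gamma^{\mathrm{th}})\to\int|u\rangle\langle u|\de\mu(u)$ in trace norm, and $N^{-1}\tr[\mathcal P\Gamma_N]\to J$.
\item We have
\begin{equation}\label{eq:liminf}
\liminf\ff(\Gamma_N)\geq\int\cE\de\mu+\frac1{1-\rho_0}\Big|J-\int j\de\mu\Big|^2 .
\end{equation}
\end{enumerate}
\end{proposition}

We call $\mu$ a \emph{limit measure} of the sequence. It is a Wigner measure in the sense of \cite{AN}. In this section we use the notation
\[
\pc=N^{1/3}\ln N,\quad P=P_{\pc},\quad P^\perp=1-P,\quad d=d_{\pc},\quad\tau=d/N,\quad\cK_>=\dU(-\Delta P^\perp).
\]
Note that $\tau$ is of order $(\ln N)^3$.

\subsection{Preparatory lemmas}

\begin{lemma}\label{lem:kin}
Fix $M\geq0$, $0<\epsilon<1$ and $\lambda\in\mathbb R^3$. Define $g(p)=p^2$ for $|p|\leq M$, $g(p)=2\lambda\cdot p-\lambda^2$ for $M<|p|\leq\pc$, and $g(p)=(1-\epsilon)p^2$ for $|p|>\pc$. Uniformly in the state $\Gamma$,
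\begin{equation}
\tr[\cK\Gamma]-\beta^{-1}S(\Gamma)-F_0^+\geq\sum_pg(p)\langle e_p,\gamma_\Gamma e_p\rangle-\epsilon N-o(N).
\end{equation}
\end{lemma}

\begin{proof}
Put $h(p)=p^2-g(p)+\epsilon>0$. The Gibbs variational principle in Fock space gives $\beta\tr[\dU(h)\Gamma]-S(\Gamma)\geq\sum_p\ln(1-e^{-\beta h(p)})$. All logarithms are negative, so this sum is at least
\[
\sum_p\ln\big(1-e^{-\beta(|p-\lambda|^2+\epsilon)}\big)+d_M\ln(1-e^{-\beta\epsilon})+\sum_{|p|>\pc}\ln(1-e^{-\beta\epsilon p^2}).
\]
The last two terms are $O(\ln N)$. Poisson summation shows $\sum_pe^{-t|p-\lambda|^2}\leq\sum_pe^{-tp^2}$ for $t>0$. Expanding the logarithm, we conclude that the first term is smallest at $\lambda=0$, where it is at least $\beta F_0^+-C\ln N$.
\end{proof}

We apply the lemma with $M=0$, $\epsilon=1/2$ and with $\lambda$ equal to zero or to plus or minus a coordinate vector. This shows that $\ff(\Gamma)\leq C$ implies
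\begin{equation}\label{eq:apriori}
\tr[(\cK_>+\cV)\Gamma]\lesssim N,\qquad|\tr[\mathcal P\Gamma]|\lesssim N .
\end{equation}
In particular, the modes above $\pc$ carry $O(N\pc^{-2})$ particles and a momentum $o(N)$.

The next lemma splits the Husimi field into an ideal thermal field and a regular remainder. Such a splitting is familiar from the variational approach to Euclidean field theory \cite{BG}.

\begin{lemma}\label{lem:coupling}
Assume $\ff(\Gamma)\leq C$ and let $\psi$ have the law $\nu_\Gamma^{\pc}$. On a suitable probability space we can write $\psi=\eta+w$. Here the $\hat\eta(p)$, $|p|\leq\pc$, are independent circular Gaussians with variances $s_p=N^{-1}(1-e^{-\beta(1+p^2)})^{-1}$, and
\begin{equation}\label{eq:w}
\E\sum_p\min\{1+p^2,\beta^{-1}\}|\hat w(p)|^2\lesssim1 .
\end{equation}
Moreover, every monomial $X$ of degree at most four in $\eta,\bar\eta$ satisfies
\begin{equation}\label{eq:wick}
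\E\|X-\E X\|_{H^{-1}}^2\lessapprox N^{-1/3}.
\end{equation}
\end{lemma}

\begin{proof}
Let $G_0$ be the state on Fock space proportional to $\exp(-\beta\,\dU(1-\Delta))$. Its relative entropy with $\Gamma$ satisfies
\[
S(\Gamma\,|\,G_0)=\beta\tr[\cK\Gamma]+\beta N-S(\Gamma)-\sum_p\ln(1-e^{-\beta(1+p^2)})\lesssim\beta N .
\]
The Husimi measure of $G_0$ is the law of $\eta$. Relative entropy decreases under measurements \cite{Lin}, so the relative entropy of the two Husimi measures is $O(\beta N)$ as well.

Talagrand's inequality \cite{Tal} states that a probability measure on $\mathbb R^n$ with relative entropy $H$ with respect to the standard Gaussian can be coupled to it with mean square distance at most $2H$. After rescaling the coordinates, it yields a coupling with $\E\sum_p|\hat w(p)|^2/s_p\lesssim\beta N$. Since $1-e^{-x}\geq\frac12\min\{x,1\}$, this is \eqref{eq:w}.

The variances satisfy
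\begin{equation}\label{eq:sp}
\max_ps_p\lesssim N^{-1/3},\qquad\sum_ps_p^2\lesssim N^{-2/3},\qquad\sum_ps_p=\tau+\rho_N\quad\text{with }\rho_N\to1-\rho_0 .
\end{equation}
Let $K(x)=\sum_ps_pe_p(x)$ be the covariance of $\eta$. By Wick's theorem, the covariance of $X(x)$ and $X(y)$ is $\lessapprox|K(x-y)|$. The integral kernel $\mathcal G$ of $(1-\Delta)^{-1}$ is in $L^2(\Lambda)$. Hence the left side of \eqref{eq:wick} is $\lessapprox\|\mathcal G\|\,\|K\|\lesssim N^{-1/3}$.
\end{proof}

Note that \eqref{eq:w} implies $\E\|w\|_{H^{1/2}}^2\lesssim1$ and $\E\|w\|_{H^1}^2\lessapprox1$.

\begin{proof}[Proof of Proposition~\ref{prop:lower}(a) and (b)]
The laws of $w$ are tight in $L^2$. Let $\mu$ be their weak limit along a subsequence. By \eqref{eq:w} and Fatou's lemma, $\int\|u\|_{H^1}^2\de\mu<\infty$. For fixed $M$ we have $P_M\eta\to0$, and $P_M\psi$ has the phase invariant law $\nu^M_{\Gamma_N}$. This proves (a) and the phase invariance of $\mu$. By \eqref{eq:apriori} we may also assume that $N^{-1}\tr[\mathcal P\Gamma_N]$ converges.

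Write $\gamma=\gamma_{\Gamma_N}$. We have $P(\gamma+1)P=N\,\E|\psi\rangle\langle\psi|$, and $\|\gamma-P\gamma P\|_1=o(N)$ by \eqref{eq:apriori}. We insert $\psi=\eta+w$ and consider the three resulting terms.

First, $N\,\E|\eta\rangle\langle\eta|-P$ differs from $\gamma^{\mathrm{th}}$ by $O(N^{2/3})$ in trace norm. Second, splitting $w$ at the momentum $R=N^{1/30}$ gives
\[
\big\|\E|w\rangle\langle\eta|\big\|_1\leq\sum_{|p|\leq R}\big(\E|\hat w(p)|^2\max_qs_q\big)^{1/2}+\big(\E\|w-P_Rw\|^2\,\E\|\eta\|^2\big)^{1/2}\lessapprox R^3N^{-1/6}+R^{-1}\to0 .
\]
Third, for fixed $M$ the fourth moment of $\|P_Mw\|$ is bounded by (G), and $\limsup\E\|w-P_Mw\|^2\lesssim M^{-2}$. Hence $\E|w\rangle\langle w|\to\int|u\rangle\langle u|\de\mu$ in trace norm. This proves (b).

It remains to see that $\mu$ lives on $\cS$. Taking the trace in (b) gives $\int\|u\|^2\de\mu=\rho_0$. By (G), $\|\psi\|^2\leq1+\tau+o(1)$ with probability tending to one. By \eqref{eq:sp}, $\|\eta\|^2-\tau\to1-\rho_0$ in probability, and by \eqref{eq:wick}, $\langle w,\eta\rangle\to0$ in probability. Thus $\|u\|^2\leq\rho_0$ almost surely, and equality follows.
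\end{proof}

\subsection{Analysis of the interaction}

We first use the kinetic energy of the modes above $\pc$ to replace $v_N$ by the scattering length. This is a version of the Dyson lemma with momentum cutoff of \cite{LSS}, which was used at positive temperature in \cite{Sei08,DS}. Put $r=N^{-1/2}$.

\begin{lemma}\label{lem:dyson}
Let $x_2,\dots,x_N\in\Lambda$, and let $I$ be the set of those $i$ for which $x_i$ has distance larger than $2r$ from all the other points. Uniformly in the points and in $\xi\in H^1(\Lambda)$,
\[
\mathfrak e(\xi):=\|\nabla P^\perp\xi\|^2+\frac12\sum_{i=2}^N\int v_N(x-x_i)|\xi(x)|^2\de x\geq(1-o(1))\frac{4\pi\fa}N\sum_{i\in I}|P\xi(x_i)|^2-o(1)\|\xi\|^2 .
\]
\end{lemma}

\begin{proof}
Let $\ell=N^{-9/10}$, and let $[\xi]_i$ be the average of $\xi$ over the sphere of radius $\ell$ around $x_i$. We apply \eqref{eq:ball} in the disjoint balls $B_\ell(x_i)$, $i\in I$, and use $\|\nabla P\xi\|_\infty\lesssim\pc^{5/2}\|\xi\|$. This gives
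\[
\Big(\frac{4\pi\fa}N\sum_{i\in I}|[\xi]_i|^2\Big)^{1/2}\leq\mathfrak e(\xi)^{1/2}+C(N\ell^3)^{1/2}\pc^{5/2}\|\xi\|,
\]
and $(N\ell^3)^{1/2}\pc^{5/2}\lessapprox N^{-1/60}$. It remains to replace $[\xi]_i$ by $P\xi(x_i)$. We have
\[
|[P\xi]_i-P\xi(x_i)|\lesssim\ell\pc^{5/2}\|\xi\|\lessapprox N^{-1/15}\|\xi\|.
\]
For $P^\perp\xi$ we compare the average at radius $\ell$ with the averages at radii in $[r/2,r]$. Integrating the radial derivative and using the Cauchy--Schwarz inequality, we find
\[
|[P^\perp\xi]_i|^2\lesssim\int_{B_r(x_i)}\ell^{-1}|\nabla P^\perp\xi|^2+r^{-3}|P^\perp\xi|^2 .
\]
These larger balls are still disjoint. Therefore
\[
N^{-1}\sum_{i\in I}|[P^\perp\xi]_i|^2\lesssim N^{-1}(\ell^{-1}+r^{-3}\pc^{-2})\,\mathfrak e(\xi)\lesssim N^{-1/10}\mathfrak e(\xi),
\]
and the claim follows from the triangle inequality.
\end{proof}

For $y\in\Lambda$ let $g_y=d^{-1/2}\sum_{|p|\leq\pc}e_p(\cdot-y)$, which is a unit vector. We put $A_y=a(g_y)$, $n_y=A_y^*A_y$ and $m=\lceil(\ln N)^4\rceil$, and we define
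\begin{equation}
\mathcal I(\Gamma)=\tau^2\int_\Lambda\tr\big[n_y(n_y-1)\mathbf 1(n_y\leq m)\,\Gamma\big]\de y .
\end{equation}

\begin{lemma}\label{lem:onemode}
If $\ff(\Gamma)\leq C$, then $N^{-1}\tr[(\cK_>+\cV)\Gamma]\geq(1-o(1))\,4\pi\fa\,\mathcal I(\Gamma)-o(1)$.
\end{lemma}

\begin{proof}
We argue for a unit vector $\Psi$ and average over the eigenvectors of $\Gamma$ at the end. Let $\Psi_y=\Psi(y,\cdot)$. Let $\cN_y$ count the particles in $B_{2r}(y)$, and put $\theta_y=\mathbf 1(\cN_y=0)$. Lemma~\ref{lem:dyson}, applied in the first variable, and the symmetry of $\Psi$ give
\begin{equation}\label{eq:afterdyson}
N^{-1}\langle\Psi,(\cK_>+\cV)\Psi\rangle\geq(1-o(1))\,4\pi\fa\,\tau\int\|\theta_yA_y\Psi_y\|^2\de y-o(1).
\end{equation}
We have $\Psi_y=\sqrt\tau A_y\Psi+\Psi_y^>$, where $\int\|\Psi^>_y\|^2\de y=N^{-1}\langle\Psi,\dU(P^\perp)\Psi\rangle$. Define $\Phi_y=\sqrt\tau\,\mathbf 1(n_y\leq m-2)A_y^2\Psi$. Then $\tau\int\|\Phi_y\|^2\de y=\mathcal I(|\Psi\rangle\langle\Psi|)$ and $\|A_y^*\Phi_y\|\lessapprox1$. Moreover,
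\begin{align}
\|\theta_yA_y\Psi_y\|^2&\geq2\re\langle\Phi_y,\theta_yA_y\Psi_y\rangle-\|\Phi_y\|^2\nonumber\\
&\geq\|\Phi_y\|^2-2\|A_y^*\Phi_y\|\,\|\Psi_y^>\|-2\|A_y^*(1-\theta_y)\Phi_y\|\,\|\Psi_y\|.\label{eq:dual}
\end{align}
After integration and averaging, the second term is $\lessapprox\pc^{-1}$ by \eqref{eq:apriori}.

For the third term, let $g_y^{\mathrm{in}}$ be the restriction of $g_y$ to $B_{2r}(y)$. Then $\|g_y^{\mathrm{in}}\|^2\lessapprox N^{-1/2}$ and $A_y(1-\theta_y)=(1-\theta_y)A_y+\theta_ya(g_y^{\mathrm{in}})$. Since $1-\theta_y\leq\cN_y$, we obtain
\[
\|A_y^*(1-\theta_y)\Phi_y\|\leq2\|\cN_y^{1/2}\Phi_y\|+\|\cN_y^{1/2}A_y\Phi_y\|.
\]
Both $\Phi_y$ and $A_y\Phi_y$ have the form $B\Psi$, where $B$ acts only on the mode $g_y$ and $\|B\|+\|[A_y,B]\|\lessapprox1$. For the pointwise annihilation operators we have $a_xB=Ba_x+g_y(x)[A_y,B]$. Integrating over $x\in B_{2r}(y)$ gives
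\[
\|\cN_y^{1/2}B\Psi\|\lessapprox\|\cN_y^{1/2}\Psi\|+N^{-1/4}.
\]
Finally, $\int\|\cN_y^{1/2}\Psi\|^2\de y=N|B_{2r}|\lesssim N^{-1/2}$ and $\int\|\Psi_y\|^2\de y=1$. The integral of the third term in \eqref{eq:dual} is thus $\lessapprox N^{-1/4}$. We insert these bounds in \eqref{eq:afterdyson}.
\end{proof}

\begin{lemma}\label{lem:quartic}
Along the subsequence that defines $\mu$, we have $\liminf\mathcal I(\Gamma_N)\geq\int\|u\|_4^4\de\mu+2(1-\rho_0^2)$.
\end{lemma}

\begin{proof}
For $z\in\mathbb C$ let $q(z)=|z|^4-4\tau|z|^2+2\tau^2$ and $q_m(z)=q(z)\mathbf 1(|z|^2\leq\tau m/4)$. Note that $q(z)\geq0$ if $|z|^2\geq4\tau$.

By (G), $|\psi(y)|^2/\tau$ is a mixture of Gamma variables with shape $n+1$, where $n$ is distributed like $n_y$. For given $n$, the expectation of $q(\psi(y))$ is $\tau^2n(n-1)$. The expectation of $q_m(\psi(y))$ is not larger than this. For $n>m$ it is at most $C\tau^2m^2e^{-m/2}=o(1)$, by the Chernoff bound. Hence
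\[
\mathcal I(\Gamma_N)\geq\E\int_\Lambda q_m(\eta+w)-o(1).
\]

Let $L=(\ln N)^3$. Let $\chi_L:\mathbb C\to[0,1]$ be the radial, piecewise linear function that equals $1$ for $|z|\leq2L$ and $0$ for $|z|\geq3L$. At points where $|\eta|\leq L$ we have
\[
q_m(\eta+w)\geq\chi_L(w)\,q(\eta+w).
\]
Indeed, $q_m=q$ at $\eta+w$ if $|w|\leq3L$, and both are nonnegative if $|w|\geq2L$. The event $|\eta(y)|>L$ has probability at most $\exp(-c(\ln N)^3)$ and contributes $o(1)$ to both sides.

We expand $q(\eta+w)$ in monomials $X$ of $\eta,\bar\eta$ and write $X=\E X+(X-\E X)$. By \eqref{eq:sp} the expectations add up to $|w|^4+4\rho_N|w|^2+2\rho_N^2$. Every remaining term has the form $(X-\E X)R(w)$ with a polynomial $R$, and $\|\chi_L(w)R(w)\|_{H^1}\lessapprox1+\|w\|_{H^1}$. By \eqref{eq:w} and \eqref{eq:wick} such a term contributes $\lessapprox N^{-1/6}$. Thus
\[
\mathcal I(\Gamma_N)\geq\E\int_\Lambda\chi_L(w)\big(|w|^4+4\rho_N|w|^2+2\rho_N^2\big)-o(1).
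\]
Replacing $L$ by a fixed $L_0$ decreases the right side and makes the integral a bounded continuous function of $w\in L^2$. We let $N\to\infty$ and then $L_0\to\infty$, and we use $4(1-\rho_0)\rho_0+2(1-\rho_0)^2=2(1-\rho_0^2)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lower}(c)}

Fix $M$, $\epsilon$ and $\lambda$. By part (b) and \eqref{eq:apriori}, the modes $|p|\leq\pc$ in Lemma~\ref{lem:kin} contribute
\[
N\int\Big[\|\nabla P_Mu\|^2+2\lambda\cdot\big(J-j(P_Mu)\big)-\lambda^2\big(1-\|P_Mu\|^2\big)\Big]\de\mu+o(N).
\]
The other modes and the interaction contribute at least $(1-\epsilon)\tr[(\cK_>+\cV)\Gamma_N]$, which we bound with Lemmas~\ref{lem:onemode} and \ref{lem:quartic}. By part (b), the external potential contributes $N\int\langle u,Vu\rangle\de\mu+N(1-\rho_0)\int V+o(N)$. We let $N\to\infty$, $M\to\infty$ and $\epsilon\to0$, in this order, and obtain
\[
\liminf\ff(\Gamma_N)\geq\int\cE\de\mu+2\lambda\cdot\Big(J-\int j\de\mu\Big)-\lambda^2(1-\rho_0).
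\]
Optimizing over $\lambda$ proves \eqref{eq:liminf}. \qed

\section{Bound for the weight of the barrier}\label{sec:barrier}

In this section and the next we consider an arbitrary sequence of reservoirs with $\|W\|\to0$. The operator
\begin{equation}
\bG=\exp(-\beta(\bH-F_*))
\end{equation}
on $\mathcal H_N\otimes\fh_{\mathrm R}$ is not normalized, and it is invariant under the time evolution. We extend $\Op(h)$ by the identity on $\fh_{\mathrm R}$.

\begin{proposition}\label{prop:barrier}
Let $E,\delta>0$. For every sufficiently large fixed $M$ and all large $N$,
\begin{equation}
\nu^M_{\bG}\big(\{y\in\fh_M:\dist(y,\cS_E)\geq\delta\}\big)\leq e^{-\beta N(E-\delta)}.
\end{equation}
\end{proposition}

The proof uses exponential moments of quadratic functions. The Golden--Thompson inequality bounds these in the wrong direction. We prove an approximate converse by conjugating the Hamiltonian in the manner of Combes and Thomas \cite{CT}.

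\begin{lemma}\label{lem:tilt}
For fixed $M$ and every fixed self-adjoint operator $Q$ on $\fh_M$, extended by zero to $L^2(\Lambda)$,
\begin{equation}\label{eq:tilt}
\limsup_{N\to\infty}\frac1{\beta N}\ln\int e^{\beta N\langle y,Qy\rangle}\de\nu^M_{\bG}(y)\leq\sup_{u\in\cS}\big[\langle u,Qu\rangle-\cE(u)\big].
\end{equation}
\end{lemma}

\begin{proof}
For a single mode and $t<1$ we have $\pi^{-1}\int e^{t|z|^2}|z\rangle\langle z|\de z=(1-t)^{-a^*a-1}$. Diagonalizing $Q$, we see that the integral in \eqref{eq:tilt} is at most $Ce^{C\beta^2N}\tr[e^{\beta B}\bG]$, where $B=\dU(Q)$.

\emph{Step 1.} We claim that, as quadratic forms and for all $0\leq\vartheta\leq\beta/2$,
\begin{equation}\label{eq:CT}
\re\big(e^{\vartheta B}\bH e^{-\vartheta B}\big)-B\geq\widetilde\bH:=H_N-\beta\cV-B+H_{\mathrm R}-o(N).
\end{equation}
The operator $e^{\vartheta B}$ is the $N$-fold tensor power of $T=e^{\vartheta Q}$. The operators $T^{\pm1}-1$ act in $\fh_M$ and have norm $O(\beta)$. Conjugation therefore changes $-\Delta+V$ by $O(\beta)$ in norm, and the conjugated coupling has norm at most $2\|W\|=o(1)$.

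For the interaction we write $T^{\pm1}\otimes T^{\pm1}=1+R_\pm$. Regarding $v_N$ as a two-particle operator, we have $\|v_N^{1/2}(P_M\otimes1)\|^2\leq d_M\|v_N\|_1\lesssim N^{-1}$. Hence $\|v_N^{1/2}R_\pm\|\lesssim\beta N^{-1/2}$, and the Cauchy--Schwarz inequality gives
\[
\re\,(1+R_+)v_N(1+R_-)\geq(1-\beta)v_N-C\beta N^{-1}.
\]
Summing over all pairs proves \eqref{eq:CT}.

\emph{Step 2.} Let $\lambda_1\leq\lambda_2\leq\dots$ be the eigenvalues of $\widetilde\bH$, and put $Y(\vartheta)=e^{\vartheta B}e^{-\vartheta\bH}$. Then $Y'=(B-e^{\vartheta B}\bH e^{-\vartheta B})Y$. For $\xi$ in the $n$-fold antisymmetric tensor power of $\mathcal H_N\otimes\fh_{\mathrm R}$, \eqref{eq:CT} and the min-max principle give
\[
\frac{\mathrm d}{\mathrm d\vartheta}\|Y(\vartheta)^{\otimes n}\xi\|^2\leq-2(\lambda_1+\dots+\lambda_n)\|Y(\vartheta)^{\otimes n}\xi\|^2 .
\]
The product of the $n$ largest singular values of $Y(\beta/2)$ is thus at most $\prod_{i\leq n}e^{-\beta\lambda_i/2}$, for every $n$. For decreasing nonnegative sequences, domination of all partial products implies domination of the sums of squares \cite[Chapter~1]{Sim}. We conclude that
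\begin{equation}\label{eq:revGT}
\tr[e^{\beta B}e^{-\beta\bH}]=\|Y(\beta/2)\|_2^2\leq\tr e^{-\beta\widetilde\bH}=e^{o(\beta N)}\tr_{\mathcal H_N}e^{-\beta(H_N-\beta\cV-B)}.
\end{equation}

\emph{Step 3.} Let $\Gamma_N$ be the Gibbs state of $H_N-\beta\cV-B$. The last trace in \eqref{eq:revGT} equals $\exp(-\beta F_*-\beta N\phi_N)$, where
\[
\phi_N=\ff(\Gamma_N)-\beta N^{-1}\tr[\cV\Gamma_N]-N^{-1}\tr[Q\gamma_{\Gamma_N}].
\]
It suffices to consider subsequences on which $\phi_N$ is bounded above. On these, Lemma~\ref{lem:kin} gives $\tr[\cV\Gamma_N]\lesssim N$, and hence $\ff(\Gamma_N)\leq C$. Proposition~\ref{prop:lower} now yields $\liminf\phi_N\geq\inf_{u\in\cS}[\cE(u)-\langle u,Qu\rangle]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:barrier}]
We may assume $\delta^2\leq\rho_0$. Put $s=2E/\delta^2$. We choose $\epsilon>0$ so small that $2s\epsilon<\delta$ and that
\begin{equation}\label{eq:overlap}
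\big|\|y\|^2-\rho_0\big|\leq\epsilon,\quad\dist(y,\cS_E)\geq\delta,\quad u\in\cS_E\quad\Longrightarrow\quad\frac{|\langle y,u\rangle|^2}{\|y\|^2}\leq\rho_0-\frac{\delta^2}2 .
\end{equation}
This is possible because the phase invariance of $\cS_E$ gives $2|\langle y,u\rangle|\leq\|y\|^2+\rho_0-\delta^2$. Let $M^2\geq E/\epsilon$.

We first apply Lemma~\ref{lem:tilt} with $Q=\pm(E/\epsilon)P_M$. Since $\cE(u)\geq M^2\|u-P_Mu\|^2$, the supremum in \eqref{eq:tilt} is at most $\pm(E/\epsilon)\rho_0$. By Chebyshev's inequality, the set $\{|\|y\|^2-\rho_0|\geq\epsilon\}$ has measure at most $e^{-\beta N(E-o(1))}$.

The points $y$ that satisfy the two conditions in \eqref{eq:overlap} form a compact set. For such a point let $Q=s|y\rangle\langle y|/\|y\|^2$. The supremum in \eqref{eq:tilt} is at most $s\rho_0-E$. For $u\in\cS_E$ this follows from \eqref{eq:overlap}, and for all other $u$ from $\cE(u)>E$. The open neighborhood $\{y':\langle y',Qy'\rangle>s(\rho_0-2\epsilon)\}$ of $y$ therefore has measure at most $e^{-\beta N(E-2s\epsilon-o(1))}$. Finitely many such neighborhoods cover the compact set, and $2s\epsilon<\delta$.
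\end{proof}

\section{Bound for the flux}\label{sec:flux}

The first lemma shows that the time derivative of $\Op(\chi)$ is localized exactly where $\chi$ varies. There is no remainder, which matters on exponential time scales.

\begin{lemma}\label{lem:flux}
Fix $M$ and a real, phase invariant function $\chi\in C_{\mathrm c}^\infty(\fh_M)$. Let $Z$ be the support of $\nabla\chi$. For large $N$ we have, on $\mathcal H_N\otimes\fh_{\mathrm R}$,
\begin{equation}
\pm\ii[\bH,\Op(\chi)]\leq N^C\Op(\mathbf 1_Z).
\end{equation}
\end{lemma}

\begin{proof}
In second quantized form,
\[
\bH=\sum_{|\alpha|,|\alpha'|\leq2}(a^*)^\alpha a^{\alpha'}\otimes X_{\alpha\alpha'}.
\]
The multi-indices refer to the modes in $\fh_M$, and $X_{\alpha\alpha'}$ acts on $\mathscr F(\fh_M^\perp)\otimes\fh_{\mathrm R}$. The term $X_{00}$ commutes with $\Op(\chi)$. Every other $X_{\alpha\alpha'}$ has norm at most $N^C$ on the sectors with at most $N$ particles. Indeed, the kinetic energy does not couple $\fh_M$ to $\fh_M^\perp$, the operators $V$ and $W$ are bounded, and $\|v_N(P_M\otimes1)\|\lesssim\|v_N\|_2\lesssim N^{1/2}$.

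We use $z$ as the variable of the symbols. From $a_p|z\rangle=z_p|z\rangle$ and $a_p^*|z\rangle\langle z|=(\bar z_p+\partial_{z_p})|z\rangle\langle z|$ we get
\[
(a^*)^\alpha a^{\alpha'}\Op(\chi)=\Op\big((\bar z-\partial_z)^\alpha z^{\alpha'}\chi\big),\qquad\Op(\chi)(a^*)^\alpha a^{\alpha'}=\Op\big((z-\partial_{\bar z})^{\alpha'}\bar z^\alpha\chi\big).
\]
The terms in which no derivative falls on $\chi$ are the same in both expressions, as the case $\chi=1$ shows. The commutator is therefore a finite sum of operators $\Op(h_{\alpha\alpha'})\otimes X_{\alpha\alpha'}$ with $|h_{\alpha\alpha'}|\leq N^C\mathbf 1_Z$.

For $\Psi\in\mathcal H_N\otimes\fh_{\mathrm R}$, the partial inner product $\Psi_z=\langle z|\Psi\rangle$ contains at most $N$ particles. Hence $|\langle\Psi_z,X_{\alpha\alpha'}\Psi_z\rangle|\leq N^C\|\Psi_z\|^2$, and integration over $z$ proves the claim.
\end{proof}

To combine this with Proposition~\ref{prop:barrier}, we turn the free energy bound \eqref{eq:close} into an operator inequality. The idea is that of the substate theorem of quantum information theory \cite{JRS}. We need the sharp exponent, which requires the condensation hypothesis as well.

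\begin{lemma}\label{lem:dom}
Let $u_*\in\cS$, and let $\Gamma_N$ be $\sigma_N$-close to $u_*$ with $\sigma_N\to0$. Then the only limit measure of $\Gamma_N$ is the uniform measure on $\cO$. For every $\delta>0$ there are operators $\Gamma_N'$ such that, for large $N$,
\begin{equation}
0\leq\Gamma_N'\leq e^{\beta N(\cE(u_*)+\delta)}\,\bG\qquad\text{and}\qquad\|\Gamma_N'-\Gamma_N\otimes e^{-\beta H_{\mathrm R}}\|_1\to0 .
\end{equation}
\end{lemma}

\begin{proof}
For $u\in\cS$ we have $|\langle u_*,u\rangle|\leq\rho_0$, with equality only on $\cO$. The first claim thus follows from Proposition~\ref{prop:lower}(b).

Put $\cE_*=\cE(u_*)$, $\widehat\Gamma=\Gamma_N\otimes e^{-\beta H_{\mathrm R}}$ and $\Xi=\widehat\Gamma^{1/2}$. On the Hilbert--Schmidt operators that vanish on $\ker\widehat\Gamma$ we define the self-adjoint operator
\[
\bL Y=N^{-1}\big[(\bH-F_*)Y+\beta^{-1}Y\ln\widehat\Gamma\big].
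\]
It is diagonal in the basis formed from the eigenvectors of $\bH$ and $\widehat\Gamma$. We regard $\bL$ as a random variable in the unit vector $\Xi$. Its mean is $\ff(\Gamma_N)+O(\|W\|)\leq\cE_*+o(1)$. By Lemma~\ref{lem:tilt} with $Q=0$,
\begin{equation}\label{eq:lowtail}
\langle\Xi,e^{-\beta N\bL}\Xi\rangle\leq\tr\bG\leq e^{o(\beta N)}.
\end{equation}

\emph{Step 1.} Let $\omega\in C_{\mathrm c}^\infty((-\infty,E'))$ be fixed with $0\leq\omega\leq1$, and put $\Xi_\omega=\omega(\bL)\Xi$. We claim that for large $N$,
\begin{equation}\label{eq:dom}
\Xi_\omega\Xi_\omega^*\leq e^{\beta NE'}\bG .
\end{equation}
Write $e^{\beta Nx/2}\omega(x)=\int h(s)e^{\ii sx}\de s$. The norm $\|h\|_1$ is bounded by a constant times the $H^1$ norm of the left side, so $\|h\|_1\leq e^{\beta NE'/2}$ for large $N$. Comparing matrix elements in the eigenbases gives
\[
\Xi_\omega=\bG^{1/2}\int h(s)\,e^{\ii s(\bH-F_*)/N}\,\widehat\Gamma^{\,\ii s/(\beta N)}\de s,
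\]
where the power of $\widehat\Gamma$ is zero on its kernel. The integral has operator norm at most $\|h\|_1$, which proves \eqref{eq:dom}.

\emph{Step 2.} Suppose that $E'<\cE_*$, and choose $E$ with $\max\{E',0\}<E<\cE_*$. The compact sets $\cS_E$ and $\cO$ are disjoint. Choose $0<\delta'<E-E'$ with $\dist(\cO,\cS_E)>2\delta'$. Then choose $M$ so large that $\|u_*-P_Mu_*\|<\delta'$ and that Proposition~\ref{prop:barrier} applies to $E$ and $\delta'$.

Let $T=\Op(\mathbf 1(\dist(\cdot,\cS_E)\geq\delta'))$, so that $0\leq T\leq1$. By the first claim and Proposition~\ref{prop:lower}(a),
\[
\|(1-T)\Xi\|_2^2\leq\tr[(1-T)\widehat\Gamma]\to0 .
\]
By \eqref{eq:dom} and Proposition~\ref{prop:barrier},
\[
\|T\Xi_\omega\|_2^2\leq e^{\beta N(E'-E+\delta')}\to0 .
\]
It follows that $\langle\Xi,\omega(\bL)\Xi\rangle=\langle(1-T)\Xi,\Xi_\omega\rangle+\langle\Xi,T\Xi_\omega\rangle\to0$.

\emph{Step 3.} By Step 2 and \eqref{eq:lowtail}, the negative part of $\bL-\cE_*$ tends to zero in mean. Since the mean of $\bL$ is at most $\cE_*+o(1)$, we conclude that $\bL\to\cE_*$ in probability. Now choose $\omega$ equal to one near $\cE_*$ and supported in $(-\infty,\cE_*+\delta)$. Then $\|\Xi-\Xi_\omega\|_2\to0$, and by \eqref{eq:dom} the operator $\Gamma_N'=\Xi_\omega\Xi_\omega^*$ has the required properties.
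\end{proof}

\section{Proof of the main results}\label{sec:proof}

We write $\cE_*=\cE(u_*)$. For $\cE_*<E<\cE_*+\cD(u_*)$, Lemma~\ref{lem:well} in Appendix~\ref{app:GP} splits $\cS_E$ into two phase invariant sets $\cW\supset\cO$ and $\cW'$ at positive distance from each other. On $\cW\setminus\cO$ we have $\cE>\cE_*$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Every $u\in\cS\setminus\cO$ with $\cE(u)\leq\cE_*$ lies in $\cW'$. It therefore satisfies $|\langle u_*,u\rangle|^2\leq\rho_0^2-c$ for some fixed $c>0$. For $s>\cE_*/c$, the functional $\cE(u)-s|\langle u_*,u\rangle|^2$ on $\cS$ is thus minimized exactly on $\cO$.

Let $\Gamma_N$ be the Gibbs state in the statement. By Proposition~\ref{prop:upper} and the Gibbs variational principle,
\[
\ff(\Gamma_N)-sN^{-1}\langle u_*,\gamma_{\Gamma_N}u_*\rangle\leq\cE_*-s\rho_0^2+o(1).
\]
Proposition~\ref{prop:lower} applies and shows that every limit measure is supported on $\cO$. Hence $N^{-1}\langle u_*,\gamma_{\Gamma_N}u_*\rangle\to\rho_0^2$, and $\ff(\Gamma_N)\leq\cE_*+o(1)$.
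\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Suppose that the claim fails for some $D$ and $\epsilon$. Then, along a sequence $N\to\infty$, there are states $\Gamma_N$ that are $\sigma_N$-close to $u_*$ with $\sigma_N\to0$, reservoirs with $\|W\|\to0$, and times $|t_N|\leq e^{D\beta N}$ at which \eqref{eq:main} is violated.

We choose $E$ with $\cE_*+D<E<\cE_*+\cD(u_*)$, and then $\delta>0$ with
\begin{equation}\label{eq:delta}
3\delta\leq\dist(\cW,\cW')\qquad\text{and}\qquad3\delta\leq E-\cE_*-D .
\end{equation}
Let $M$ be so large that Proposition~\ref{prop:barrier} applies and that $\|u-P_Mu\|<\delta$ for all $u\in\cS_E$. Pick a phase invariant function $\chi\in C_{\mathrm c}^\infty(\fh_M)$ with $0\leq\chi\leq1$ that equals one near $\{\dist(\cdot,\cW)\leq\delta\}$ and is supported in $\{\dist(\cdot,\cW)<2\delta\}$. On the support $Z$ of $\nabla\chi$ we then have $\dist(\cdot,\cS_E)\geq\delta$.

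\emph{The state stays in the well.} Let $\Gamma_N'$ be as in Lemma~\ref{lem:dom}, and put $\Gamma_N'(t)=e^{-\ii t\bH}\Gamma_N'e^{\ii t\bH}$. Since $\bG$ commutes with $\bH$, we have $\Gamma_N'(t)\leq e^{\beta N(\cE_*+\delta)}\bG$ for all $t$. Lemma~\ref{lem:flux}, Proposition~\ref{prop:barrier} and \eqref{eq:delta} give
\begin{equation}\label{eq:leak}
\Big|\frac{\mathrm d}{\mathrm dt}\tr[\Op(\chi)\Gamma_N'(t)]\Big|\leq N^Ce^{\beta N(\cE_*+\delta)}\,\nu^M_{\bG}(Z)\leq N^Ce^{-\beta N(D+\delta)}.
\end{equation}
By the first statement of Lemma~\ref{lem:dom}, $\tr[\Op(\chi)\Gamma_N]\to1$. We integrate \eqref{eq:leak} up to $t_N$ and use that the unitary evolution preserves trace distances. This yields
\begin{equation}\label{eq:stay}
\tr[\Op(\chi)\Gamma_N(t_N)]\to1 .
\end{equation}

\emph{The state stays at the bottom of the well.} The energy and the entropy of the total system are conserved. The entropy is subadditive, and every state of the reservoir has nonnegative free energy by our normalization of $H_{\mathrm R}$. Therefore
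\[
\ff(\Gamma_N(t_N))\leq\ff(\Gamma_N)+2\|W\|\leq\cE_*+o(1).
\]
Let $\mu$ and $J$ be given by Proposition~\ref{prop:lower} for the sequence $\Gamma_N(t_N)$. By \eqref{eq:stay}, $\chi(P_Mu)=1$ for $\mu$-almost every $u$. If such a $u$ satisfies $\cE(u)\leq E$, then $\dist(u,\cW)<3\delta$, and hence $u\in\cW$. It follows that $\cE(u)\geq\cE_*$ almost surely, with equality only on $\cO$. On the other hand, \eqref{eq:liminf} gives
\[
\int\cE\de\mu+\frac1{1-\rho_0}\Big|J-\int j\de\mu\Big|^2\leq\cE_* .
\]
Thus $\mu$ is supported on $\cO$ and $J=j(u_*)$. By Proposition~\ref{prop:lower}(b), both quantities in \eqref{eq:main} are $o(N)$ at time $t_N$ along a subsequence. This is a contradiction.
\end{proof}

Corollary~\ref{cor:main} follows from Theorem~\ref{thm:main} and Proposition~\ref{prop:landau}, because $j(u_k)=\rho_0k$ and $j$ is Lipschitz on bounded subsets of $H^1$. Proposition~\ref{prop:landau} is proved in Appendix~\ref{app:GP}.

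\appendix

\section{The scattering equation}\label{app:scat}

We recall the following facts from \cite[Appendix~C]{LSSY}. Let $v$ be supported in $[0,R_0]$, let $b>R_0/N$, and put $\fa_N=\fa/N$. The scattering length is characterized by
\begin{equation}\label{eq:scat}
\min\Big\{\int_{B_b}|\nabla\xi|^2+\tfrac12v_N|\xi|^2\ :\ \xi\in H^1(B_b),\ \xi=1\text{ on }\partial B_b\Big\}=\frac{4\pi\fa_N}{1-\fa_N/b}.
\end{equation}
The minimizer $f$ is radial and satisfies $0\leq f\leq1$. For $R_0/N\leq|x|\leq b$ it equals $(1-\fa_N/|x|)/(1-\fa_N/b)$. We extend it by one outside $B_b$. For $b\geq2R_0/N$, the explicit formula and the Cauchy--Schwarz inequality in $B_{R_0/N}$ give
\begin{equation}\label{eq:fbounds}
\int(1-f^2)\lesssim b^2/N,\qquad\int|\nabla f|\lesssim b/N .
\end{equation}
The functional in \eqref{eq:scat} is convex and rotation invariant, so averaging over rotations does not increase it. Consequently, for all $\xi\in H^1(B_b)$,
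\begin{equation}\label{eq:ball}
\int_{B_b}|\nabla\xi|^2+\tfrac12v_N|\xi|^2\geq4\pi\fa_N\,\Big|\frac1{4\pi b^2}\int_{\partial B_b}\xi\Big|^2 .
\end{equation}

\section{Properties of the Gross--Pitaevskii functional}\label{app:GP}

\begin{lemma}\label{lem:well}
Let $\cE(u_*)<E<E^\sharp:=\cE(u_*)+\cD(u_*)$. Then $\cS_E$ is the union of two phase invariant sets $\cW\supset\cO$ and $\cW'$ with $\dist(\cW,\cW')>0$, such that $\cE>\cE(u_*)$ on $\cW\setminus\cO$. The set $\cW'$ may be empty.
\end{lemma}

\begin{proof}
Let $\cW$ consist of those $u\in\cS_E$ that can be joined to $u_*$ by an $H^1$-continuous path in $\cS$ on which $\cE<E^\sharp$. Put $\cW'=\cS_E\setminus\cW$. Both sets are phase invariant, and the last claim follows from \eqref{eq:depth}.

Let $u,u'\in\cS_E$ with $\|u-u'\|\leq\delta$. Since $V\geq0$, the functional $\cE$ is convex on $H^1$. On the segment from $u$ to $u'$ we thus have $\cE\leq E$, and the squared norm lies between $\rho_0-\delta^2/4$ and $\rho_0$. After normalization we obtain a path in $\cS$ on which $\cE\leq E(1-\delta^2/(4\rho_0))^{-2}$. For small $\delta$ this is less than $E^\sharp$. Hence $\dist(\cW,\cW')\geq\delta$.
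\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:landau}]
A neighborhood of the orbit of $u_k$ in $\cS$ is parametrized by
\[
u=e^{\ii\alpha}e_k\big(\sqrt{\rho_0-\|\xi\|^2}+\xi\big),\qquad\int\xi=0,\qquad\|\xi\|_{H^1}\leq R,
\]
with small $R$. The energy does not depend on $\alpha$ and is a smooth function of $\xi\in H^1$. For $V=0$,
\[
\cE(u)-\cE(u_k)=\sum_{p\neq0}\Big[(p^2+2k\cdot p)|\hat\xi(p)|^2+4\pi\fa\rho_0\big|\hat\xi(p)+\overline{\hat\xi(-p)}\big|^2\Big]+O(\|\xi\|_{H^1}^3).
\]
In the variables $(\hat\xi(p),\overline{\hat\xi(-p)})$, the pair $\{p,-p\}$ contributes the matrix
\[
\begin{pmatrix}p^2+2k\cdot p+8\pi\fa\rho_0&8\pi\fa\rho_0\\8\pi\fa\rho_0&p^2-2k\cdot p+8\pi\fa\rho_0\end{pmatrix}.
\]
Its trace is positive and its determinant is $p^4+16\pi\fa\rho_0p^2-4(k\cdot p)^2$. If the determinant is negative for some $p$, then $u_k$ is not a local minimizer.

Under \eqref{eq:landau} all these matrices are positive definite, and they equal $p^2(1+o(1))$ for large $p$. The quadratic form is therefore coercive in $H^1$. For small fixed $R$, the energy is then uniformly convex on the ball $\|\xi\|_{H^1}\leq R$, and on the boundary it exceeds its value at $\xi=0$ by at least $cR^2$.

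The term $\int V|u|^2$ and its first two derivatives in $\xi$ are $O(\|V\|_\infty)$ on this ball. For small $\|V\|_\infty$ both properties thus persist, with smaller constants. The energy has a unique minimizer $\xi_*$ in the ball, and $\|\xi_*\|_{H^1}\lesssim\|V\|_\infty$. Let $u_*$ be the corresponding function with $\alpha=0$. By uniqueness, every path admitted in \eqref{eq:depth} must cross the boundary $\|\xi\|_{H^1}=R$. Hence $\cD(u_*)\geq cR^2/2$.
\end{proof}

\end{document}
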